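# The Exact Rate of Anderson Localization in Soliton Turbulence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Schrödinger operator whose potential is the soliton turbulence of El, Krylov, Molchanov and Venakides, that is, the thermodynamic limit of finite-gap KdV potentials with random phases. We prove their conjecture that its negative spectrum is pure point. We then find the exact exponential rate of dynamical localization in expectation, and of all positive moments of the eigenfunction tails. The rate is given by one nonlinear integral equation of thermodynamic Bethe ansatz type and is strictly smaller than the Lyapunov exponent. In the zero-density limit the difference is of the order of the square root of the density.

## 1. Introduction

The statistical theory of solitons began with Zakharov's rarefied gas [2]. El, Krylov, Molchanov and Venakides [1] proposed to obtain a dense, spatially uniform gas from $N$-gap potentials with uniformly distributed phases, by letting $N\to\infty$ with exponentially narrow bands. They called the limit *soliton turbulence*, argued for its existence through the rotation number, and showed that the linear phases become Poissonian. They also conjectured that a typical realization has pure point spectrum on $(-1,0)$.

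Later work has mostly concerned macroscopic quantities. The construction led to El's kinetic equation [3], and its dispersion relations were solved by potential theory in [4]. Bonnemain, Doyon and El [5] conjectured that the thermodynamics of the gas obeys a classical thermodynamic Bethe ansatz. Related large deviation principles are known for the Toda chain [6, 7]. On the microscopic side, there are results on deterministic infinite-soliton limits [8], on approximating finite-gap solutions by multisolitons [9], and on the positions of solitons in a multisoliton field [10].

The conjecture of [1] lies outside the usual theory of one-dimensional localization [11], because the potential is analytic and is determined by its values on any interval. Exact rates of dynamical localization are rare even within that theory. Jitomirskaya, Krüger and Liu [12] proved that for the supercritical Diophantine almost Mathieu operator the rate in expectation equals the Lyapunov exponent. Macera [13] showed that this equality can fail for the Anderson model. For the related generalized Lyapunov exponent, exact results are known only for special kinds of disorder, see [14].

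In this work we compute the rate for soliton turbulence with arbitrary positive continuous scaling functions. The results are the following.

- The thermodynamic limit is an infinite-soliton potential built from a Poisson process conditioned on one event of positive probability. This precise form of the statement of [1] is our starting point (Theorem 1).
- The negative spectrum is pure point, as conjectured in [1] (Theorem 3).
- **Dynamical localization holds in expectation with an exact rate**, and so does the decay of every positive moment of the eigenfunction tails. This is the main result (Theorem 3). The rates solve a variational problem, which reduces to one integral equation (Theorem 2).
- The limit is ergodic, and each eigenfunction decays at the Lyapunov rate, which is strictly larger than the rate in expectation (Theorems 2 and 4).
- At small density of states $f$, the rate in expectation at energy $-\eta^2$ is $\eta(1-\sqrt{8f(\eta)})$, up to an error of first order in the density (Theorem 5).

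We single out the dominant term of a tau function, as Lax, Levermore and Venakides did [15, 16]. The new step is a correlation inequality that separates the solitons on the two sides of the origin. It reduces localization to a large deviation problem for a Poisson process. Soliton condensates are not treated.

## 2. Basic Preliminaries

Let the spectrum consist of $[0,\infty)$ and $N$ bands $[r_{2j-1},r_{2j}]=\{-\eta^2:\eta\in J_j\}$, where $J_j\subset(0,1]$ is an interval with midpoint $\eta_j$. We take the thermodynamic scaling of [1] in the form
$$
\eta_j\ge\frac cN,\quad |\eta_j-\eta_k|\ge \frac cN\ \ (j\ne k),\quad \frac1N\sum_j\delta_{\eta_j}\to\varphi\,d\eta,\quad \max_j\Big|\frac{\log|J_j|}{N}+\gamma(\eta_j)\Big|\to0 . \tag{1}
$$
The functions $\varphi,\gamma$ are continuous and strictly positive on $[0,1]$, and we put $\rho=\varphi/(2\gamma)$. The positive constants $c,C$ may change from line to line. Spectral integrals are over $(0,1)$.

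For $\operatorname{Re}\kappa\ge0$ and a measure or density $\sigma$ on $[0,1]$, put
$$
G(\kappa,\mu)=\log\Big|\frac{\kappa+\mu}{\kappa-\mu}\Big|,\qquad G\sigma(\kappa)=\int G(\kappa,\mu)\,\sigma(d\mu),\qquad \ell_\sigma(\kappa)=\operatorname{Re}\kappa-G\sigma(\kappa).
$$
The kernel $G$ is the Green function of the right half-plane, so it is nonnegative and positive definite. The operator $G$ is compact on $L^1(0,1)$ and maps bounded functions to continuous ones.

The *stochastic soliton lattice* of [1] is given by the Its–Matveev formula [17], which in real form reads
$$
\nu_N(x)=C_N-2\partial_x^2\log\Theta_N(x),\qquad \Theta_N(x)=\sum_{\mathbf m\in\mathbf Z^N}e^{\mathbf m\cdot(\mathbf z+x\mathbf U)-\mathbf m\cdot B\mathbf m}. \tag{2}
$$
Here $\mathbf z$ is uniform on $\mathbf R^N/2B\mathbf Z^N$, and $iB/\pi$ is the Riemann matrix for $\alpha$-cycles around the bands. The jump of the $j$-th normalized holomorphic differential across the bands is a real measure $\sigma_j$ with $\sigma_j(J_k)=\delta_{jk}$. By Cauchy's formula, the differential is a multiple of $d\int\log\frac{\kappa+\mu}{\kappa-\mu}\,\sigma_j(d\mu)$, where $E=-\kappa^2$. Hence $G\sigma_j$ is constant on each $J_k$, and the usual expressions for the data in (2) become
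$$
B_{jk}=G\sigma_j|_{J_k},\qquad U_j=2\int\eta\,d\sigma_j,\qquad C_N=\sum_j\Big(r_{2j-1}+r_{2j}+2\int_{J_j}\eta^2d\sigma_j\Big). \tag{3}
$$

A *configuration* $\omega$ is a set of points $(\eta_j,y_j,s_j)$ with distinct $\eta_j\in(0,1]$, real $y_j$, and signs $s_j=\pm1$. For finite $S\subset\omega$ put
$$
w_x(S)=\exp\Big\{\sum_{j\in S}(2s_j\eta_jx-y_j)-\sum_{j\ne k\in S}s_js_kG(\eta_j,\eta_k)\Big\},
$$
where the last sum is over ordered pairs, and define
$$
\tau(x)=\sum_Sw_x(S),\qquad \zeta=-2\partial_x^2\log\tau . \tag{4}
$$
For finite $\omega$ this is the "in-out" representation of a multisoliton [10]. We write $\langle\cdot\rangle_x$ for the average over $S$ with weights $w_x(S)/\tau(x)$. We call the point $j$ *on* if $s_j=1$ and $j\in S$, or if $s_j=-1$ and $j\notin S$, and *off* otherwise. Let $\pi_j(x)$ be the probability that $j$ is on.

Suppose that $\omega$ is finite. Summing over the set of points that are on, one finds that $\tau$ is, up to a factor $e^{ax+b}$, the Kay–Moses determinant $\det(1+A)$, with $A_{jk}=c_jc_ke^{(\eta_j+\eta_k)x}/(\eta_j+\eta_k)$. So $-2\le\zeta\le0$, the negative eigenvalues are $-\eta_j^2$, and the normalized eigenfunctions satisfy $\int_{-\infty}^x\psi_j\psi_k=[A(1+A)^{-1}]_{jk}$, see [18, 19]. The set of points that are on is determinantal with this symmetric kernel. Therefore
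$$
\pi_j(x)=\int_{-\infty}^x\psi_j^2, \tag{5}
$$
and any two points are negatively correlated. Conditioning on the state of a point gives a law of the same form, so we obtain:

**(M)** *Conditioning other points to be on lowers $\pi_j(x)$. Conditioning them to be off raises it.*

We shall often use the Mecke formula [20]. For a Poisson process with intensity $\Lambda$ and $\Phi\ge0$,
$$
\mathbf E\sum_{T\subset\omega,\ |T|=M}\Phi(T,\omega\setminus T)=\frac1{M!}\int\mathbf E\,\Phi(T,\omega)\,\Lambda^M(dT).
$$

## 3. Poisson Representation of the Thermodynamic Limit

Let $\mathbf P_0$ be the Poisson law with intensity $\rho(\eta)\,d\eta\,dy$ on $y>0$ for each sign. Let $\omega_R$ be the part of $\omega$ with $y\le R$. With $\kappa_j=s_j\eta_j$, Cauchy's determinant gives
$$
w_0(S)=\det\Big(\frac{2\kappa_j}{\kappa_j+\kappa_k}\,e^{-(y_j+y_k)/2}\Big)_{j,k\in S}.
$$
We bound the determinant by the product of its absolute row sums. For complex $x$ this gives
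$$
|w_x(S)|\le\prod_{j\in S}e^{2|x|}b_j,\qquad b_j=e^{-y_j}+\sum_{k\in\omega\setminus j}\frac{2e^{-(y_j+y_k)/2}}{|\eta_j-\eta_k|}. \tag{6}
$$
By subadditivity of the square root,
$$
\mathbf E_0\sum_{y_j>R}b_j^{1/2}\le Ce^{-R/4}. \tag{7}
$$
Thus almost surely $\tau$ is entire, $\tau\ge1$ on the real axis, and the tau functions of $\omega_R$ converge to it locally uniformly.

Define
$$
V=\{\omega:\ w_0(S)\le1\ \text{for all finite }S\subset\omega\}.
$$
This event is preserved by removing points. It has positive probability: for large $R$, with positive probability $\omega_R$ is empty and $\sum b_j<\log2$, and then $\tau(0)<2$. We put $\mathbf P=\mathbf P_0(\cdot\,|V)$.

**Theorem 1.** *Under (1), $\nu_N$ converges in law, locally uniformly with all derivatives, to the process $\zeta$ of (4), where $\omega$ has law $\mathbf P$. In particular, $\zeta$ is stationary.*

**Proof.** The density of $\sigma_j$ in $\eta$ is $\pm P_j(E)\prod_{i\le2N}|E-r_i|^{-1/2}$, where $E=-\eta^2$ and $P_j$ is a real polynomial of degree at most $N-1$. Since $\sigma_j(J_k)=0$, this polynomial has a zero $e_k$ in each band $k\ne j$. The factor $|E-e_k|\,|(E-r_{2k-1})(E-r_{2k})|^{-1/2}$ equals $1+O(e^{-cN})$ on the other bands, and its integral over $J_k$ is $O(e^{-cN})$. So $\sigma_j$ differs from the arcsine law $\alpha_j$ of $J_j$ by $O(e^{-cN})$ in total variation.

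Now $B_{jk}=\int G\alpha_k\,d\sigma_j$. Also $G\alpha_k\le CN$ everywhere, and $G\alpha_k=\log(8\eta_k/|J_k|)+O(e^{-cN})$ on $J_k$. With (3), this gives $C_N\to0$ and, uniformly in $j\ne k$,
$$
B_{jk}=G(\eta_j,\eta_k)+O(e^{-cN}),\quad B_{jj}=N\gamma(\eta_j)+o(N),\quad U_j=2\eta_j+O(e^{-cN}). \tag{8}
$$

As a fundamental domain for $\mathbf z$ take the Voronoi cell
$$
V_N=\{\mathbf z:\ \mathbf m\cdot\mathbf z\le\mathbf m\cdot B\mathbf m\ \text{ for all }\mathbf m\}.
$$
It lies in the box $|z_j|\le B_{jj}$. We may therefore take $\mathbf z$ uniform in the box and condition on $V_N$ at the end. Put $s_j=\operatorname{sgn}z_j$ and $y_j=B_{jj}-|z_j|$. These pairs are independent, with density $1/(2B_{jj})$ for each sign. By (1) and (8), the points $(\eta_j,y_j,s_j)$ with $y_j\le R$ converge in law to $\omega_R$ under $\mathbf P_0$. The spacing condition in (1) gives (7) uniformly in $N$.

Spread the charge $m_j$ over a circle of radius $c/(3N)$ about $\eta_j$ (Onsager's device). Positivity of the Green energy and (8) give $\sum_{j\ne k}B_{jk}m_jm_k\ge-C|\mathbf m|^2\log N$. Write $m_j=s_ji_j$. For bounded complex $x$, the corresponding term of $\Theta_N$ is at most
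$$
\prod_jN^{Ci_j^2}\exp\{-B_{jj}i_j(i_j-1)-y_ji_j\}.
$$
If $i_j\notin\{0,1\}$, the expression in braces is at most $-B_{jj}i_j^2/2$. So the terms with some $i_j\notin\{0,1\}$ sum to at most $Ce^{-cN}\prod_j(1+N^Ce^{-y_j})$. The logarithm of this product has mean $O(\log^2N)$, so these terms tend to zero in probability.

By (8), the remaining terms equal $w_x(S)(1+O(e^{-cN}))$, where $S=\{j:i_j=1\}$. By (6) and (7), those containing a point with $y_j>R$ are negligible in probability as $R\to\infty$, uniformly in $N$. Hence $\Theta_N$ and its largest term with $\mathbf m\neq0$ at $x=0$ converge jointly in law to $\tau$ and $\max_{S\ne\emptyset}w_0(S)$. This maximum equals $1$ with probability zero, and $\mathbf P_0(V)>0$. So the conditioning on $V_N$ passes to the limit. Q.E.D.

**Remark.** If $\eta_jx$ is replaced by $\eta_jx-4\eta_j^3t$ in $w_x$, the same estimates show that each realization extends to a global solution of $u_t-6uu_x+u_{xxx}=0$, as a limit of multisolitons.

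## 4. Density of States and the Rate Function

**Definition.** A nonnegative $g\in L^1(0,1)$ is *admissible* if $\ell_g\ge0$ on $(0,1]$. For such $g$ and positive $n\in L^1$, put
$$
I_n(g)=\int\Big(g\log\frac{g}{2n\ell_g}-g+2n\ell_g\Big)d\mu\ \in[0,\infty].
$$
For $0<\theta\le1$ and $\eta\in(0,1]$, define
$$
\Gamma_\theta(\eta)=\inf_{g\ \rm admissible}\{\theta\,\ell_g(\eta)+I_\rho(g)\}. \tag{9}
$$

Note that $I_n(g)=0$ exactly when $g=2n\ell_g$ almost everywhere. The next lemma is close to results of [4].

**Lemma.** *(a) If $g\ge0$ is integrable and $\ell_g\ge0$ a.e. on $\{g>0\}$, then $\ell_g\ge0$ in the whole right half-plane.*

*(b) For each positive $n\in L^1$ there is an admissible $g$ with $g=2n\ell_g$. It satisfies $\ell_g(\eta)>0$ at each $\eta\in(0,1]$ near which $n$ is bounded.*

**Proof.** (a) Restrict $g$ to a compact subset of $(0,1]$ on which $g$ is bounded and $\ell_g\ge0$. For the restricted density, $\ell$ is continuous and is harmonic off this set. It is nonnegative on the set, on the imaginary axis, and in the lower limit at infinity. Apply the maximum principle, and exhaust $\{g>0\}$ by such sets.

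(b) The map $g\mapsto2n(\ell_g)_+$ is continuous and compact on $\{0\le g\le2n\}\subset L^1$. Schauder's theorem gives a fixed point, which is admissible by (a).

Suppose that $n$ is bounded near $\eta$ and $\ell_g(\eta)=0$. Then $\ell_g$ is continuous at $\eta$, so $g(\mu)\to0$ as $\mu\to\eta$. Hence
$$
\ell_g(\eta+ir)=\frac12\int\log\Big(1+\frac{r^2}{(\eta-\mu)^2}\Big)g(\mu)\,d\mu+O(r^2)=o(r).
$$
This contradicts Hopf's lemma, since $\ell_g$ is positive and harmonic in the upper quadrant. Q.E.D.

Let $f$ be the solution for $n=\rho$. The equation $f=2\rho\ell_f$ is the dispersion relation $\gamma f/\varphi+Gf=\eta$ of [1, 3]. Its bounded solution is unique because $G$ is positive definite. We show in Section 7 that $f$ is the density of states of $\zeta$ and $\ell_f$ is its Lyapunov exponent.

**Theorem 2.** *For $0<\theta\le1$ and $\eta\in(0,1]$, the equation*
$$
\log\frac{n(\mu)}{\rho(\mu)}+2\,G(n-\rho)(\mu)=\theta\,G(\mu,\eta) \tag{10}
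$$
*has a unique positive solution $n\in L^1(0,1)$, and*
$$
\Gamma_\theta(\eta)=\theta\eta-2\int\mu\,\big(n(\mu)-\rho(\mu)\big)\,d\mu . \tag{11}
$$
*The function $\Gamma_\theta(\eta)$ is continuous in $(\theta,\eta)$, and $0<\Gamma_\theta(\eta)<\theta\,\ell_f(\eta)$.*

Equation (10) is the Bethe ansatz equation of [5] with an added logarithmic source at $\eta$.

**Proof.** For positive $n\in L^1$, let $d$ be the left side of (10) minus the right side. Let $g$ be admissible, with $gd\in L^1$. The symmetry of $G$ gives
$$
\theta\ell_g(\eta)+I_\rho(g)=\theta\eta-2\int\mu(n-\rho)\,d\mu+I_n(g)+\int gd\,d\mu . \tag{12}
$$
The integrals rearranged here are finite because $Gg(\mu)\le\mu$.

Suppose that $n$ solves (10), and take $g$ from Lemma (b). Then $I_n(g)=0$, so (12) shows that $g$ minimizes (9) and that (11) holds. Since $n\le Ce^{\theta G(\cdot,\eta)}$, we have $\ell_g>0$ away from $\eta$. For another solution $\tilde n$, (12) gives $I_{\tilde n}(g)=0$, so $\tilde n=n$. Clearly $n\ne\rho$, and therefore $I_\rho(g)>0$ and $I_n(f)>0$. These give the two strict inequalities.

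For $\theta<1$, a solution exists by Schauder's theorem. It is applied to the map $n\mapsto\rho\, e^{\theta G(\cdot,\eta)-2G(n-\rho)}$ on the set $0\le n\le\rho\,e^{\theta G(\cdot,\eta)+2G\rho}$, whose upper bound is integrable.

We next show that all solutions with $\theta\le1$ and $\eta$ in a compact subset of $(0,1]$ are uniformly integrable. Put $u=\log(1/|\mu-\eta|)$, and let $m(u)$ be the mass of $n$ within distance $e^{-u}$ of $\eta$. The bound $n\le Ce^u$, together with (11) and $\Gamma_\theta\ge0$, gives $\int n\le C$. Also $G(\mu,\mu')\ge\min(u,u')-C$, so $Gn(\mu)\ge\int_0^um-C$. Then (10) yields
$$
-m'(u)\le C\exp\Big(-2\int_0^um\Big).
$$
Multiplying by $2m$ and integrating over $(u,\infty)$, we get $m(u)^2\le Ce^{-2um(u)}$. So $m(u)\to0$ uniformly. With $n\le Ce^u$, this proves uniform integrability.

By compactness of $G$, a weak limit of solutions along $(\theta_k,\eta_k)\to(\theta,\eta)$ solves the limiting equation. This gives existence for $\theta=1$, and continuity follows from (11). Q.E.D.

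## 5. Localization in Soliton Turbulence

Let $H=-\partial_x^2+\zeta$. For a closed interval $K\subset(0,1]$ of positive length, let $P_K$ be the spectral projection of $H$ onto $\{-\eta^2:\eta\in K\}$.

**Theorem 3.** *Almost surely the spectrum of $H$ in $(-\infty,0)$ is pure point. The eigenvalues are the numbers $-\eta_j^2$, $j\in\omega$; they are simple and dense in $[-1,0]$. For the normalized eigenfunctions put*
$$
a_j(L)=\|\psi_j\|_{L^2(-\infty,0)}\,\|\psi_j\|_{L^2(L,\infty)} .
$$
*Then for every $p>0$,*
$$
\lim_{L\to\infty}\frac1L\log\mathbf E\sum_{\eta_j\in K}a_j(L)^p=-\min_{\eta\in K}\Gamma_{\min(p,1)}(\eta), \tag{13}
$$
*and*
$$
\lim_{L\to\infty}\frac1L\log\mathbf E\sup_{t\in\mathbf R}\big\|\mathbf 1_{(L,\infty)}\,e^{-itH}P_K\,\mathbf 1_{(-\infty,0)}\big\|=-\min_{\eta\in K}\Gamma_1(\eta). \tag{14}
$$

The upper bounds and the spectral statement are proved here, and the lower bounds in Section 6. Until the eigenfunctions have been constructed, we *define* $a_j(L)^2=\pi_j(0)(1-\pi_j(L))$, in agreement with (5). Property (M) and the monotonicity of $\pi_j$ in $x$ pass from $\omega_R$ to $\omega$ by (6).

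Let $\omega^\pm$ be the parts of $\omega$ with $s=\pm1$. For finite $T\subset\omega^+$, write $\ell_T$ for $\ell_\sigma$ with $\sigma=L^{-1}\sum_{k\in T}\delta_{\eta_k}$. Expanding the quadratic form in $w_L$ about $T$ gives
$$
\frac{w_L(T\triangle S)}{w_L(T)}=w_0'(S),\qquad y_k'=s_k'\big(s_ky_k-2L\,\ell_{T\setminus k}(\eta_k)\big). \tag{15}
$$
Here $w'$ belongs to the configuration $\omega'=\{(\eta_k,y_k',s_k')\}$, in which $s_k'=-s_k$ for $k\in T$ and $s'_k=s_k$ otherwise.

**Step 1: separation of the two sides.** Fix $0<\theta<\min(p,1)$. Add a point $(\eta,y,s)$ to $\omega$. The odds that it is on are $e^{-sy}F_x(\omega)$, where
$$
F_x(\omega)=\Big\langle\exp\Big\{2s\Big(\eta x-\sum_{k\in S}s_kG(\eta,\eta_k)\Big)\Big\}\Big\rangle_x^{\,s}
$$
is nondecreasing in $x$. With $v=e^{-sy}$, its amplitude satisfies
$$
a^2=\frac{vF_0}{(1+vF_0)(1+vF_L)}\le\min\Big(vF_0,\ \frac{F_0}{F_L},\ \frac1{vF_L}\Big).
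$$
Therefore
$$
\int_0^\infty a^p\,\frac{dv}v\le \Big(\frac{F_0}{F_L}\Big)^{p/2}\Big(\frac4p+\log\frac{F_L}{F_0}\Big)\le C\Big(\frac{F_0}{F_L}\Big)^{\theta/2}.
$$
Since $\mathbf P\le C\mathbf P_0$, the Mecke formula gives
$$
\mathbf E\sum_{\eta_j\in K}a_j^p\le C\sup_{\eta\in K,\ s=\pm1}\mathbf E_0\,(F_0/F_L)^{\theta/2}. \tag{16}
$$

Removing a point of $\omega^+$ conditions it to be off, and removing a point of $\omega^-$ conditions it to be on. So (M) gives
$$
F_0(\omega)\le F_0(\omega^-),\qquad F_L(\omega)\ge F_L(\omega^+), \tag{17}
$$
and the two right-hand sides are independent under $\mathbf P_0$.

Let $T$ maximize $w_L$ over finite subsets of $\omega^+$. Then $T$ is *stable*, meaning that
$$
y_j\le2L\ell_{T\setminus j}(\eta_j)\quad(j\in T),\qquad y_k\ge2L\ell_T(\eta_k)\quad(k\in\omega^+\setminus T).
$$
Condition the points of $T$ to be on. By (M) and (15),
$$
F_L(\omega^+)\ge e^{2L\ell_T(\eta)}F_0(\omega''),\qquad \omega''=\{(\eta_k,y_k',1):k\in\omega^+\setminus T\}.
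$$

In a configuration of one sign, $w_0(S)\le\prod_{k\in S}e^{-y_k}$ and $\tau\ge1$. Using also $\langle X^{-1}\rangle\ge\langle X\rangle^{-1}$, we see that both $F_0$ and $1/F_0$ are at most
$$
\Big\langle e^{2\sum_{k\in S}G(\eta,\eta_k)}\Big\rangle_0\le D:=\prod_k\big(1+e^{-y_k+2G(\eta,\eta_k)}\big).
$$
Hence $F_0/F_L\le D(\omega^-)D(\omega'')e^{-2L\ell_T(\eta)}$. The inequality $(1+X)^{\theta/2}-1\le X^{\theta/2}$ and the exponential formula for Poisson processes give
$$
\mathbf E_0D(\omega^\pm)^{\theta/2}\le\exp\Big\{\frac2\theta\int\rho\,e^{\theta G(\eta,\mu)}d\mu\Big\}\le C,
$$
because $\theta<1$.

Now sum over all stable $T$ by the Mecke formula. The second stability condition has probability at most $\exp(-2L\int\rho\,\ell_T)$. Given this condition, $\omega''$ is Poisson with intensity $\rho$ on a subset of $\{y'\ge0\}$. Since $D$ increases when points are added, the bound on its moment still applies. Thus $\mathbf E_0(F_0/F_L)^{\theta/2}\le CZ_L(\eta)$, where
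$$
Z_L(\eta)=\sum_{M\ge0}\frac1{M!}\int e^{-\theta L\ell_T(\eta)-2L\int\rho\,\ell_T}\prod_{j=1}^M2L\rho(\eta_j)\big(\ell_{T\setminus j}(\eta_j)\big)_+\,d\eta_j . \tag{18}
$$

**Step 2: the large deviation bound.** Suppose that the integrand of (18) is nonzero. For the smallest $\eta_j$ we have $G(\eta_j,\eta_k)\ge2\eta_j$ for all $k\ne j$, so $2(M-1)<L$. For $L\ge2$, the measure $L^{-1}\sum\delta_{\eta_j}$ therefore lies in the compact set $\mathcal M$ of measures on $[0,1]$ of mass at most $1$.

Fix $(\sigma,\eta_0)\in\mathcal M\times K$, a function $\phi\in C[0,1]$, and $r>0$. The kernel $G(\mu+ir,\mu')$ is continuous and increases to $G(\mu,\mu')$ as $r\downarrow0$. Also $G\rho$ is continuous. If $L^{-1}\sum\delta_{\eta_j}$ lies in a small neighbourhood of $\sigma$ and $L$ is large, it follows that
$$
\ell_{T\setminus j}(\eta_j)\le\ell_\sigma(\eta_j+ir)+r,\qquad \int\rho\,\ell_T\ge\int\rho\,\ell_\sigma-r,\qquad 1\le e^{\sum_j\phi(\eta_j)-L\int\phi\,d\sigma+Lr}.
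$$
Insert these bounds in (18) and sum the exponential series. For $\eta$ near $\eta_0$, the neighbourhood contributes at most $e^{LX}$, where
$$
X=-\theta\eta_0-2\int\rho\,\ell_\sigma-\int\phi\,d\sigma+\int2\rho\,\big(\ell_\sigma(\mu+ir)+r\big)_+\,e^{\theta G(\mu,\eta_0)+\phi}\,d\mu+4r .
$$

Let $r\to0$, and put $h=2\rho(\ell_\sigma)_+e^{\theta G(\cdot,\eta_0)}\in L^1$. We use the variational formula for relative entropy [21]:
$$
\inf_\phi\Big\{\int e^\phi h\,d\mu-\int\phi\,d\sigma\Big\}=-\int\Big(g\log\frac gh-g\Big)d\mu
$$
if $\sigma=g\,d\mu$ with $g=0$ a.e. on $\{h=0\}$. Otherwise the infimum is $-\infty$. In the first case $g$ is admissible by Lemma (a), and the resulting value of $X$ is
$$
-\theta\ell_g(\eta_0)-I_\rho(g)\le-\Gamma_\theta(\eta_0).
$$
A finite cover of $\mathcal M\times K$ now gives
$$
\limsup_{L\to\infty}\frac1L\log\sup_{\eta\in K}Z_L(\eta)\le-\min_K\Gamma_\theta .
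$$
Letting $\theta\uparrow\min(p,1)$ and using Theorem 2, we obtain the upper bound in (13).

**Step 3: the spectrum.** Let $H_R$ and $\psi_j^R$ belong to $\omega_R$. The potentials are uniformly bounded and converge locally uniformly, so $H_R\to H$ in the strong resolvent sense. Along a subsequence, every $\psi_j^R$ converges locally uniformly to a solution $\psi_j\in L^2$ of $H\psi_j=-\eta_j^2\psi_j$. By (5), $\psi_j^2=\pi_j'$.

We have $0<\pi_j<1$, and $a_j(L)$ is nonincreasing in $L$. By Step 2, it tends to zero almost surely for every $j$. So $\pi_j$ is not constant, and $\psi_j\neq0$.

By (5) and (6), $\int_{-X}^X(\psi_j^R)^2\le C(X,\omega)\,b_j$ uniformly in $R$, and $\sum b_j<\infty$. For compactly supported $\phi\in L^2$ and $h\in C_c(-\infty,0)$, dominated convergence then gives
$$
(\phi,h(H)\phi)=\lim_R\sum_{j\in\omega_R}h(-\eta_j^2)\,|(\phi,\psi_j^R)|^2=\sum_{j\in\omega}h(-\eta_j^2)\,|(\phi,\psi_j)|^2 .
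$$
Thus the negative spectrum is pure point, and the projection onto $-\eta_j^2$ is $\psi_j\otimes\psi_j$. This forces $\|\psi_j\|=1$. Since $0<\pi_j<1$ and $\pi_j'=\psi_j^2$, formula (5) holds for $\omega$, and the two definitions of $a_j$ agree. The $\eta_j$ are dense because $\rho>0$.

Finally, each eigenprojection in the range of $P_K$ is a time average of $e^{-it(H+\eta_j^2)}P_K$. Hence
$$
\max_{\eta_j\in K}a_j(L)\le\sup_t\big\|\mathbf 1_{(L,\infty)}e^{-itH}P_K\mathbf 1_{(-\infty,0)}\big\|\le\sum_{\eta_j\in K}a_j(L). \tag{19}
$$
This gives the upper bound in (14).

## 6. Resonant Pairs and Sharpness of the Rate

For the lower bounds we fill $(0,L)$ with a gas of density $g$ and place two nearly resonant solitons at its ends. This is a version of Mott's resonant pairs [22].

Fix $\eta$ in the interior of $K$ and an admissible $g$ with $I_\rho(g)<\infty$. The functions $g_k=(1-1/k)\min(g,k)\mathbf 1_{[1/k,1]}$ increase to $g$. They satisfy $\ell_{g_k}(\mu)\ge\mu/k$ and $\ell_{g_k}\downarrow\ell_g$. Since $g_k\log(g_k/2\rho\ell_{g_k})\le g\log_+(g/2\rho\ell_g)$, Fatou's lemma gives $\limsup I_\rho(g_k)\le I_\rho(g)$. We may therefore assume that $g$ is bounded, vanishes near $0$, and has $\ell_g>0$ on $(0,1]$.

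We prove that for $0<\beta\le\ell_g(\eta)$, small $\delta>0$ and large $L$,
$$
\mathbf P\Big\{\max_{\eta_j\in K}a_j(L)\ge e^{-L(\ell_g(\eta)-\beta+3\delta)}\Big\}\ge e^{-L(I_\rho(g)+\beta+C\delta)}, \tag{20}
$$
with $C$ independent of $\delta$. Take $\beta=\ell_g(\eta)$ if $p\ge1$, and let $\beta\to0$ if $p<1$. Then let $\delta\to0$ and optimize over $g$ and $\eta$. Together with (19), this gives the lower bounds in (13) and (14).

**The background.** Let $\mathbf Q$ be the Poisson law whose intensity at $(\mu,y,s)$ is

- $g/(2\ell_g-2\delta)$ if $s=1$ and $\delta L<y<2L\ell_g(\mu)-\delta L$;
- $\rho$ if $s=1$ and $y>2L\ell_g(\mu)+\delta L$, or if $s=-1$ and $y>\delta L$;
- zero elsewhere.

Let $T$ be the set of points in the first region. Their spectral parameters form a Poisson process of intensity $Lg$. The relative entropy of $\mathbf Q$ with respect to $\mathbf P_0$ is
$$
L\int\Big(g\log\frac g{2\rho(\ell_g-\delta)}-g+2\rho(\ell_g+\delta)\Big)d\mu=L\big(I_\rho(g)+O(\delta)\big).
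$$

**The pair.** Add two points $*$ and $\circ$, with $s_*=1$, $s_\circ=-1$, and
$$
\eta_*-\eta\in[0,1/L],\qquad \eta_\circ-\eta_*\in[e^{-\beta L},2e^{-\beta L}],
$$
$$
y_*-2L\ell_g(\eta)-2\delta L\in[0,1],\qquad y_\circ-2\delta L\in[0,1].
$$
Such pairs have total intensity at least $cL^{-1}e^{-\beta L}$.

For a given pair, let $\mathcal A$ be the event that the background has no points where the intensity of $\mathbf Q$ vanishes, and that the following hold:

1. $\big|L^{-1}\#\{k\in T:\eta_k\le\mu\}-\int_0^\mu g\big|\le L^{-1/3}$ for all $\mu$.
2. $|\eta_j-\eta_k|\ge(y_j+y_k)^{-3}$ for all pairs of the enlarged configuration except $\{*,\circ\}$.
3. $\sum_ky_k^{-2}\le1$.

The first condition fails with $\mathbf Q$-probability $O(L^{-1/3})$, by Kolmogorov's maximal inequality. The other two fail with probability $O(1/L)$, by first moments, because the intensity is bounded and all $y_k\ge\delta L$. So $\mathbf Q(\mathcal A)\to1$ uniformly in the pair. The entropy inequality
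$$
\mathbf Q(\mathcal A)\log\frac1{\mathbf P_0(\mathcal A)}\le H(\mathbf Q|\mathbf P_0)+\log2
$$
then gives $\mathbf P_0(\mathcal A)\ge e^{-L(I_\rho(g)+C\delta)}$.

For large $L$, the pair $\{*,\circ\}$ is the only one that violates the inequality in condition 2. So the enlarged configuration determines the pair. By the Mecke formula, the set of enlarged configurations has $\mathbf P_0$-probability at least the right side of (20). It remains to check that they lie in $V$ and that $a_*$ is large.

**The tau function at $0$ and at $L$.** Consider $\sum_jb_j$ from (6). The pair $\{*,\circ\}$ contributes at most
$$
Ce^{\beta L-(y_*+y_\circ)/2}\le Ce^{-2\delta L}.
$$
The other terms contribute at most $\sum e^{-y_j}+C(\sum y_j^3e^{-y_j/2})^2$, by condition 2. This tends to zero by condition 3, since $y_j\ge\delta L$. Hence $\tau(0)\le2$, and $V$ holds.

At $x=L$ we use (15). By condition 2, the distance from $\eta_k$ to the spectral parameters of $T\setminus k$ is at least $\Delta=(y_k+2L)^{-3}$. Truncate $G(\eta_k,\cdot)$ at height $\log(2/\Delta)$. This leaves its values on $T\setminus k$ unchanged and changes its integral against $g$ by $O(\Delta)$. The truncated function has total variation at most $2\log(2/\Delta)$. Integrating by parts and using condition 1, we get
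$$
|y_k'-v_k|\le CL^{2/3}\log(y_k+2L),\qquad v_k=|y_k-2Ls_k\ell_g(\eta_k)| .
$$
By construction $v_k\ge\max(\delta L,\,y_k-2L)$, so $y_k'\ge c_\delta\,y_k$ for all $k$. Also $y_*'+y_\circ'=2L\ell_g(\eta)+4\delta L+o(L)$. The estimate of $\sum b_j$ therefore applies to $\omega'$ as well, and $\tau(L)\le2w_L(T)$.

Since $*\notin T$, we conclude that $1-\pi_*(L)\ge1/2$. On the other hand,
$$
\pi_*(0)\ge\tfrac12w_0(\{*,\circ\})=\tfrac12e^{-y_*-y_\circ+2G(\eta_*,\eta_\circ)}\ge c\,e^{-2L(\ell_g(\eta)-\beta+2\delta)} .
$$
This proves (20) and completes the proof of Theorem 3. Q.E.D.

## 7. Ergodicity and the Lyapunov Exponent

We now compare the rate in expectation with the decay in a typical realization.

**Theorem 4.** *The process $\zeta$ is ergodic. Its Lyapunov exponent at energy $-\eta^2$ is $\ell_f(\eta)$, and its density of states in the variable $\eta$ is $f$. Almost surely, for every $j$,*
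$$
\lim_{x\to\infty}\frac1x\log\|\psi_j\|_{L^2(x,\infty)}=\lim_{x\to\infty}\frac1x\log\|\psi_j\|_{L^2(-\infty,-x)}=-\ell_f(\eta_j).
$$

**Proof.** Let $s_j=1$; the other case follows by reflection. Let $\tilde\tau,\tilde\zeta$ belong to $\omega\setminus j$. Then $q=\tilde\tau/\tau=1-\pi_j=\int_x^\infty\psi_j^2$, so
$$
\tilde\zeta=\zeta-2(\log q)''=\zeta+\frac{4\psi_j\psi_j'}q+\frac{2\psi_j^4}{q^2}. \tag{21}
$$
This is the double commutation formula [23]. In particular, $\tilde\zeta-\zeta\to0$ as $x\to-\infty$.

For ergodicity we use a Hopf-type argument. Take a bounded uniformly continuous functional of the potential. By Birkhoff's theorem, its averages over shifts to $+\infty$ and to $-\infty$ exist and have a common value $\Phi(\omega)$ a.e. on $V$. By the Mecke formula, configurations obtained by removing finitely many points almost surely avoid the exceptional set.

Removing a point with $s_j=1$ does not change the average at $-\infty$. Removing one with $s_j=-1$ does not change the average at $+\infty$. Hence $\Phi(\omega)=\Phi(\omega\setminus\omega_R)$ for all $R$. So $\Phi$ agrees on $V$ with a tail function of the Poisson process. By Kolmogorov's zero–one law it is constant, which proves ergodicity.

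Next, by the Thouless formula, the Lyapunov exponent of $\nu_N$ at energy $-\kappa^2$ is $\ell_\sigma(\kappa)$, where $\sigma$ is its density of states on $\bigcup J_k$. It vanishes on the bands. Integrating against $\sigma_j$ gives
$$
\sum_kB_{jk}\,\sigma(J_k)=U_j/2 .
$$
By (8) all $B_{jk}$ are positive for large $N$, so $\sigma(J_j)\le C/N$. Every weak limit of $\sigma$ therefore has a bounded density $g$. Multiply the $j$-th equation by $\phi(\eta_j)/N$, with $\phi$ continuous, and sum over $j$. In the limit we get $\gamma g+\varphi\,Gg=\varphi\eta$, so $g=f$.

At nonreal energies the Lyapunov exponent is $-\mathbf E\operatorname{Re}m_+$, where $m_+$ is the Weyl function [11]. The $\nu_N$ are uniformly bounded, by the trace formula, so this expectation passes to the limit by Theorem 1. The Lyapunov exponent of $\zeta$ is thus $\ell_f(\kappa)$ for nonreal $\kappa$. Both functions are subharmonic [24], so they agree for all $\kappa$ with $\operatorname{Re}\kappa>0$. The Thouless formula then identifies $f$ as the density of states.

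Finally, the conclusion of Oseledets' theorem holds almost surely at each fixed energy. By Fubini's theorem and the Mecke formula, it holds almost surely for $\tilde\zeta$ at energy $-\eta_j^2$, for every $j$. By (21), $\chi=\psi_j/q$ solves $-\chi''+\tilde\zeta\chi=-\eta_j^2\chi$, and
$$
1/q=1+\int_{-\infty}^x\chi^2 .
$$
So $\chi$ is square integrable at $-\infty$ but not at $+\infty$. Since $\ell_f(\eta_j)>0$, this implies $\int_{-\infty}^x\chi^2=e^{2\ell_f(\eta_j)x+o(|x|)}$ as $x\to\pm\infty$. Both limits follow. Q.E.D.

## 8. The Zero-Density Limit of the Localization Rate

As in [1], we dilute the gas by replacing $\gamma$ with $\gamma/\varepsilon$. Then $\rho$ becomes $\varepsilon\rho$, and $f=2\varepsilon\rho\,\ell_f$ gives
$$
f(\eta)=2\varepsilon\rho(\eta)\eta+O(\varepsilon^2),\qquad \ell_f(\eta)=\eta+O(\varepsilon).
$$
The rate in expectation has a much larger correction.

**Theorem 5.** *If $\rho$ is Hölder continuous at $\eta\in(0,1)$, then as $\varepsilon\to0$,*
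$$
\Gamma_1(\eta)=\eta\Big(1-\sqrt{8f(\eta)}\Big)+O(\varepsilon).
$$

**Proof.** We construct an approximate solution of (10) with $\theta=1$. Put $u=\log(1/|\mu-\eta|)$, $u_0=(4\varepsilon\rho(\eta)\eta)^{-1/2}$, and
$$
n(\mu)=\varepsilon\rho(\mu)\,e^{G(\mu,\eta)}\,(1+u/u_0)^{-2}.
$$
By the Hölder condition, the image of $n\,d\mu$ under $\mu\mapsto u$ has density $(u+u_0)^{-2}+O(\varepsilon e^{-cu})$ on $u>0$. Hence
$$
\int n\,d\mu=\frac1{u_0}+O(\varepsilon),\qquad \int\mu\,n\,d\mu=\frac\eta{u_0}+O(\varepsilon).
$$
The kernel satisfies
$$
|G(\mu,\mu')-\min(u,u')|\le C+|\log\mu'|+\big|\log(1-e^{-|u-u'|})\big| .
$$
The integral of the right side against $n(\mu')\,d\mu'$ is $O(\sqrt\varepsilon)$, uniformly in $\mu$. Moreover,
$$
\int_0^\infty\frac{\min(u,u')}{(u'+u_0)^2}\,du'=\log(1+u/u_0).
$$
Thus $Gn=\log(1+u/u_0)+O(\sqrt\varepsilon)$, and the function $d$ in (12) is $O(\sqrt\varepsilon)$ uniformly.

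Take $g$ from Lemma (b). Then $I_n(g)=0$ and $g\le2n$, so (12) gives $\Gamma_1(\eta)\le\eta-2\eta/u_0+O(\varepsilon)$.

For the opposite bound, replace $n$ by $e^{C\sqrt\varepsilon}n$ with $C$ large. Then $0\le d\le C(1+Gn)$, so (12) applies to every admissible $g$ and gives $\Gamma_1(\eta)\ge\eta-2\eta/u_0+O(\varepsilon)$. Since $2/u_0=\sqrt{8f(\eta)}+O(\varepsilon^{3/2})$, the theorem follows. Q.E.D.
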